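# Asymptotics in Serre's problem on toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective split toric variety over $\mathbb Q$ with torus $T$, and let $\mathscr B$ be any finite subgroup of $\operatorname{Br}T$, transcendental classes included. We count the rational points of anticanonical height at most $B$ at which $\mathscr B$ vanishes. If there is one such point, then outside an explicit thin set their number is asymptotic to $cB(\log B)^a(\log\log B)^b$ with $c>0$. The exponents are read off from the fan and the residues of $\mathscr B$, and removing a further thin set cannot lower them. We deduce this from a theorem on local conditions which also covers families of diagonal quadrics.

## 1. Introduction

A basic question about a family of Diophantine equations is how many of its members are soluble. For conics, and more generally for products of Severi–Brauer varieties, this amounts to asking how often a finite group of Brauer classes specializes to zero. In Subsection 1.1 we answer this question for classes on a split torus. In Subsection 1.2 we place the answer in a wider framework.

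### 1.1. Specializations of Brauer classes

Serre [Se90] gave upper bounds for the number of vanishing specializations and asked whether they are sharp. Hooley [Ho93] and Guo [Gu95] showed that they are for diagonal conics. Loughran and Smeets [LS16] extended the upper bounds to general fibrations over projective space. Asymptotic formulas were found by Loughran, Rome and Sofos [LRS22] for diagonal conics, and by Chan, Koymans and Rome [CKR25] for products of conics with monomial coefficients over projective space.

For other toric varieties, the case of the trivial group is Manin's conjecture, proved by Batyrev and Tschinkel [BT98]. Loughran [Lo18] treated algebraic classes on anisotropic tori. In all these results the order of growth is
$$B(\log B)^{\rho-\Delta-1},\tag{1.1}$$
where $\rho$ is the Picard rank and $\Delta$ measures the ramification.

However, Browning, Lyczak and Sarapin [BLS23] found a family over $\mathbb P^1\times\mathbb P^1$ in which a thin set contributes more than (1.1). Wilson [Wi24] then showed that a factor $\log\log B$ survives the removal of that set. Our first theorem gives the general law.

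Let $T=\mathbb G_m^d$, and let $X\supset T$ be a smooth projective toric variety. Denote by $v_\alpha\in\mathbb Z^d$, $\alpha\in\mathcal A$, the primitive generators of the rays of its fan, so that $\rho=|\mathcal A|-d$. Let $\varphi\colon\mathbb R^d\to\mathbb R$ be linear on each cone, with $\varphi(v_\alpha)=1$. We apply $\operatorname{ord}_p$ and $\log|\cdot|$ to points of $T$ coordinatewise. An *anticanonical height* is a function
$$H(t)=H_f(t)\,e^{\varphi(-\log|t|)}\prod_\nu h_\nu(t),\qquad H_f(t)=\prod_p p^{\varphi(\operatorname{ord}_pt)}.$$
Here $\nu$ runs over the places of $\mathbb Q$. The functions $h_\nu\colon X(\mathbb Q_\nu)\to(0,\infty)$ are continuous, locally constant for finite $\nu$, and equal to $1$ for almost all $\nu$.

**Definition 1.1.** Let $\delta_\alpha\in(0,1]$ for $\alpha\in\mathcal A$. A non-empty set $J\subset\mathcal A$ is *balanced* if $\sum_{\alpha\in J}x_\alpha v_\alpha=0$ for some numbers $x_\alpha>0$. Put
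$$\gamma(J)=\sum_{\alpha\in J}\delta_\alpha-\operatorname{rank}\{v_\alpha:\alpha\in J\},\qquad a=\max_{J\text{ balanced}}\gamma(J)-1 .$$
A balanced set attaining the maximum is *critical*. Let $b+1$ be the largest number of terms in a strictly increasing chain of critical sets. The last member of any such longest chain is called *dominant*.

For $q_0\in\mathbb N$ let
$$Z=\{t\in T(\mathbb Q):\text{ the vectors }\operatorname{ord}_pt\bmod2,\ p\nmid q_0,\text{ do not span }\mathbb F_2^d\}.$$
This set is thin. Indeed, at each of its points some monomial $t^m$ with $0\ne m\in\{0,1\}^d$ lies in one of finitely many square classes.

Given a finite subgroup $\mathscr B\subset\operatorname{Br}T$, let $\partial_\alpha\mathscr B$ be its group of residues along the boundary divisor $D_\alpha$.

**Theorem A.** *Suppose that $\mathcal S=\{t\in T(\mathbb Q):\mathfrak b(t)=0\text{ for all }\mathfrak b\in\mathscr B\}$ is non-empty, and put $\delta_\alpha=1/|\partial_\alpha\mathscr B|$. If $q_0$ is sufficiently divisible, then there is $c>0$ such that*
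$$\#\{t\in\mathcal S\setminus Z:H(t)\le B\}\sim cB(\log B)^a(\log\log B)^b.\tag{1.2}$$
*The order of magnitude is unchanged if any further thin set is removed.*

Since $\gamma(\mathcal A)=\rho-\Delta$ with $\Delta=\sum_\alpha(1-\delta_\alpha)$, we can say exactly when (1.1) is correct.

**Corollary 1.2.** *The count in (1.2) has order (1.1) if and only if $\gamma(J)<\gamma(\mathcal A)$ for every balanced $J\neq\mathcal A$. This holds whenever $\Delta<1$ or $\rho=1$.*

**Example 1.3.** Write $(t_i,t_j)$ for the quaternion class.

1. Let $X$ be the del Pezzo surface of degree $6$, and let $\mathscr B$ be generated by $(t_1,t_2)$. Every $\delta_\alpha$ equals $1/2$, and the count is asymptotic to $cB$.
2. Let $X=(\mathbb P^1)^d$ with $d\ge2$, and let $\mathscr B$ be generated by $\sum_{i<d}(t_i,t_{i+1})$. Every balanced set has $\gamma=0$, and the count is asymptotic to $cB(\log\log B)^{d-1}/\log B$. For $d=2$ this is the order found by Wilson.
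3. Let $X=(\mathbb P^1)^3$, and let $\mathscr B$ be generated by the three classes $(t_i,t_j)$ with $i<j$. Then $a=-3/2$, whereas $\rho-\Delta-1=-5/2$. Thus (1.1) fails by a factor $\log B$, whichever thin set is removed.

### 1.2. A wider framework

For odd $p$ and $t\in T(\mathbb Q_p)$, let $\sigma_p(t)\in\mathbb F_2^d$ record the square classes of the units $t_ip^{-\operatorname{ord}_pt_i}$.

**Definition 1.4.** Let $8\mid q_0$. A family of sets $\Omega_\nu\subset T(\mathbb Q_\nu)$ is *admissible of level $q_0$* if the following hold.

1. Each $\Omega_\nu$ is invariant under an open subgroup of $T(\mathbb Q_\nu)$, and $T(\mathbb Z_p)\subset\Omega_p$ for $p\nmid q_0$.
2. For each $\alpha$ there is a non-empty set $E_\alpha\subset(\mathbb Z/q_0)^\times\times\mathbb F_2^d$, invariant under adding $v_\alpha$ to the second coordinate, such that
$$t\in\Omega_p\iff(p,\sigma_p(t))\in E_\alpha\qquad\text{whenever }p\nmid q_0,\ \operatorname{ord}_pt=v_\alpha .$$

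We let $\delta_\alpha$ be the density of $E_\alpha$ in $(\mathbb Z/q_0)^\times\times\mathbb F_2^d$.

**Theorem B.** *Let $(\Omega_\nu)$ be admissible of level $q_0$, and assume $h_p=1$ for $p\nmid q_0$. If $\mathcal S=\{t\in T(\mathbb Q):t\in\Omega_\nu\text{ for all }\nu\}$ is non-empty, then both conclusions of Theorem A hold for $\mathcal S$.*

**Corollary 1.5.** *Let $k\ge3$, let $c_1,\dots,c_k$ be non-zero integers, and let $m_1,\dots,m_k\in\mathbb Z^d$. Let $\mathcal S$ be the set of $t\in T(\mathbb Q)$ for which the quadric $\sum_jc_jt^{m_j}y_j^2=0$ has a rational point. Then $\mathcal S$ is defined by an admissible family, so it is either empty or satisfies (1.2).*

**Remark 1.6.** We use the method of linked indices of Heath-Brown [HB93] and Fouvry–Klüners [FK07]. Similar expansions appear for conics in [FI10, LRS22, CKR25]. The difficulty here is that the main term may come from boxes whose sides have entirely different sizes. A saving in a short variable then cannot pay for even a slight loss in a long one. We sort the terms by their largest oscillating variable and show that the longer variables cause no loss.

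We obtain $c$ as a convergent series. We do not obtain an error term, and we do not treat non-split tori or other number fields.

**Structure of the paper.** In Section 2 we deduce Theorem B from two propositions on counting in boxes, which are proved in Section 3. Section 4 contains the proofs of Theorem A and the corollaries.

## 2. Counting points of bounded height

Implied constants may depend on $X$, $H$, $(\Omega_\nu)$, $q_0$, and on exponents named $\varepsilon$ or $A$. We write $\|\cdot\|$ for the supremum norm.

### 2.1. Proof of Theorem B

For $u\in T(\mathbb Q)$, let $q_u$ be the product of $q_0$ and the primes $p\nmid q_0$ with $\operatorname{ord}_pu\neq0$. Given a non-empty $J\subset\mathcal A$, call $(u,J)$ *generic* if the vectors $v_\alpha$ ($\alpha\in J$) and $\operatorname{ord}_pu$ ($p\nmid q_0$) together span $\mathbb F_2^d$. For $n\in\mathbb N^J$ put
$$t_u(n)=u\prod_{\alpha\in J}n_\alpha^{v_\alpha},\qquad\text{where }x^v=(x^{v_1},\dots,x^{v_d}).$$
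Let $q$ be a multiple of $q_u$. We call $n$ *good* if $\prod n_\alpha$ is squarefree and coprime to $q$, and $t_u(n)\in\Omega_p$ for all $p\mid\prod n_\alpha$.

**Proposition 2.1.** *Let $(u,J)$ be generic and let $M_\alpha\ge1$. The number of good $n$ with $M_\alpha<n_\alpha\le eM_\alpha$ for all $\alpha\in J$ is*
$$\ll q^\varepsilon\prod_{\alpha\in J}M_\alpha(\log eM_\alpha)^{\delta_\alpha-1}.$$

**Proposition 2.2.** *Fix a generic pair $(u,J)$, a modulus $q$ as above, and $r\in((\mathbb Z/q)^\times)^J$. There is $\kappa(r)\ge0$ such that, for each fixed $\theta\in(1,e]$, the number of good $n\equiv r\pmod q$ with $M_\alpha<n_\alpha\le\theta M_\alpha$ is*
$$(\kappa(r)+o(1))\prod_{\alpha\in J}(\theta-1)M_\alpha(\log M_\alpha)^{\delta_\alpha-1}$$
*as $\min M_\alpha\to\infty$. If every $r_\alpha\equiv1\pmod{q_u}$, then $\kappa(r)>0$.*

No relation between the $M_\alpha$ is assumed. To add up the boxes we need a lemma on integrals. For $x\in\mathbb R_{\ge0}^{\mathcal A}$ put
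$$\pi(x)=\sum x_\alpha v_\alpha,\qquad\ell(x)=\sum x_\alpha,\qquad W(x)=\prod(1+x_\alpha)^{\delta_\alpha-1}.$$
For balanced $J$ let
$$P_J(L)=\{x\in\mathbb R^J_{\ge0}:\pi(x)=0,\ \ell(x)=L\},$$
with Lebesgue measure on its affine span. The set $\mathcal A$ is balanced because the fan is complete. Write $\Lambda(L)=L^a(\log L)^b$. Let $G(R,L)$ be the set of $x$ such that, for some dominant $J$, we have $x_\alpha\ge\log L$ on $J$ and $x_\alpha\le R$ off $J$.

**Lemma 2.3.** *The following hold as $L\to\infty$.*

1. *For every balanced $J$ we have $\int_{P_J(L)}W\ll\Lambda(L)$.*
2. *We have $\lim_{R\to\infty}\limsup_{L\to\infty}\Lambda(L)^{-1}\int_{P_{\mathcal A}(L)\setminus G(R,L)}W=0$.*
3. *For dominant $J$ there is $c_J>0$ such that, uniformly for $1\le R\le\log L$,*
$$\int_{P_J(L)\cap[R,\infty)^J}\ \prod_{\alpha\in J}x_\alpha^{\delta_\alpha-1}\,dx\sim c_J\Lambda(L).$$

We also use the following comparison. If $J$ is balanced, $L\ge1$ and $y\in\mathbb R_{\ge0}^J$, then
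$$W(y)\ll\varrho^{|\mathcal A|}\int_{x\in P_J(L),\ \|x-y\|\le C\varrho}W(x)\,dx,\qquad\varrho=1+\|\pi(y)\|+|L-\ell(y)|,\tag{2.1}$$
for a suitable constant $C$. Indeed, by Hoffman's theorem [Hf52], the distance from a point to a non-empty polyhedron is at most the largest violation of its constraints times a constant depending only on their coefficient matrix. So $y$ is within $O(\varrho)$ of some $x_0\in P_J(L)$. The set $x_0+L^{-1}(P_J(L)-x_0)$ is a translate of $P_J(1)$ inside $P_J(L)$. Finally, $W(y)\le(1+\|x-y\|)^{|\mathcal A|}W(x)$.

From now on $L=\log B$.

**Lemma 2.4.** *Let $J$ be dominant and $(u,J)$ generic. Suppose that, for $n$ coprime to $q$, the numbers $h_p(t_u(n))$ depend only on $n\bmod q$. Then the number of good $n\equiv r\pmod q$ with*
$$H(t_u(n))\le B,\qquad\log n_\alpha\ge\tfrac12\log L\quad(\alpha\in J)$$
*is $(C_r\kappa(r)+o(1))B\Lambda(L)$, for some $C_r>0$.*

*Proof assuming Proposition 2.2 and Lemma 2.3.* Put $x_\alpha=\log n_\alpha$. For the tuples in question,
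$$\log H(t_u(n))=\ell(x)+\Phi(\pi(x)),$$
where $\Phi(w)$ differs from $\varphi(-\log|u|-w)+\log h_\infty(ue^w)$ by a constant. Since $X(\mathbb R)$ is compact, $\Phi$ is uniformly continuous. It grows at least linearly in $\|w\|$.

Tile $\mathbb R^J$ by cubes of side $\log\theta$. By Proposition 2.2, a cube whose coordinates all tend to infinity contains $\kappa(r)+o(1)$ times as many points $x$ as its mass under $e^{\ell(x)}\prod x_\alpha^{\delta_\alpha-1}dx$. Approximating our region from inside and outside by cubes changes $\Phi$ by an amount which tends to $0$ as $\theta\to1$. It therefore suffices to evaluate the mass of the region
$$\ell(x)+\Phi(\pi(x))\le L,\qquad x_\alpha\ge\tfrac12\log L+O(1).$$

We slice it according to $w=\pi(x)$ and $D=L-\ell(x)$. These are independent coordinates because $J$ is balanced. Up to a positive constant, the mass equals
$$B\int_{\pi(\mathbb R^J)}\int_{\Phi(w)}^\infty e^{-D}Q_L(w,D)\,dD\,dw,$$
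where $Q_L(w,D)$ is the integral of $\prod x_\alpha^{\delta_\alpha-1}$ over the slice.

For fixed $(w,D)$, a bounded translation carries the slice into $P_J(L)$ and changes the integrand by a factor $1+o(1)$. Hence $Q_L(w,D)\sim c_J\Lambda(L)$ by Lemma 2.3(3). Integrating (2.1) over the slice and using Lemma 2.3(1) gives
$$Q_L(w,D)\ll(1+\|w\|+|D|)^{O(1)}\Lambda(L).$$
The lemma follows by dominated convergence, with $C_r$ a positive multiple of $\int e^{-\Phi(w)}dw$. ∎

*Proof of Theorem B assuming Propositions 2.1 and 2.2 and Lemma 2.3.* For $t\in T(\mathbb Q)$, let $n_\alpha(t)$ be the product of the primes $p\nmid q_0$ with $\operatorname{ord}_pt=v_\alpha$. Write
$$t=u(t)\prod_{\alpha\in\mathcal A}n_\alpha(t)^{v_\alpha},\qquad x_\alpha(t)=\log n_\alpha(t).$$
As the fan is smooth, $\varphi\ge2$ at every lattice point other than $0$ and the $v_\alpha$. Consequently
$$\sum_uH_f(u)^{-3/4}<\infty,\tag{2.2}$$
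where $u$ runs over the values of $u(t)$.

*Step 1: an upper bound.* Fix such a $u$ and a vector $y\in\mathbb Z_{\ge0}^{\mathcal A}$. Let $N(u,y)$ count the $t\in\mathcal S\setminus Z$ with $H(t)\le B$, $u(t)=u$ and $\lceil x_\alpha(t)\rceil=y_\alpha$ for all $\alpha$. Put $z=\log H_f(u)$ and $D=L-\ell(y)$.

If $N(u,y)\ne0$, the height condition gives
$$D\ge z+\varphi(-\log|u|-\pi(y))-O(1).$$
Since $\|\log|u|\|\ll z$, this implies $\|\pi(y)\|\ll1+|D|$. Also, either $y=0$ or $(u,\operatorname{supp}y)$ is generic, because $t\notin Z$. Proposition 2.1, with $q=q_u\le q_0e^z$ and $\varepsilon=1/8$, yields
$$N(u,y)\ll Be^{z/8-D}W(y)\ll Be^{-3z/4}e^{-D/8}W(y).$$
By (2.1) there is $\eta>0$ such that
$$N(u,y)\ll\frac B{H_f(u)^{3/4}}\int_{P_{\mathcal A}(L)}e^{-\eta\|x-y\|}W(x)\,dx.\tag{2.3}$$
Summing over $u$ and $y$ shows that the left side of (1.2) is $O(B\Lambda(L))$.

Call $t$ *$R$-regular* if $H_f(u(t))\le R$ and, for some dominant $J$, we have $x_\alpha(t)\ge\frac12\log L$ on $J$ and $x_\alpha(t)\le2R$ off $J$. If $t$ is not $R$-regular and $L$ is large, then either $H_f(u)>R$ or $y$ is at distance at least $R$ from $G(R,L)$. By (2.2), (2.3) and Lemma 2.3(2), such points contribute at most $(\varepsilon_R+o(1))B\Lambda(L)$, where $\varepsilon_R\to0$ as $R\to\infty$.

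*Step 2: the limit.* For dominant $J$ and $u\in T(\mathbb Q)$, let $\mathcal N_{J,u}(B)$ be the set of $t\in\mathcal S\setminus Z$ with
$$H(t)\le B,\qquad u(t)\prod_{\alpha\notin J}n_\alpha(t)^{v_\alpha}=u,\qquad x_\alpha(t)\ge\tfrac12\log L\quad(\alpha\in J).$$
Suppose this set is non-empty for some $B$. Then $(u,J)$ is generic. Let $q$ be a sufficiently high power of $q_u$. For $n$ coprime to $q$, the numbers $h_p(t_u(n))$, and the conditions $t_u(n)\in\Omega_\nu$ for $\nu\mid q_u\infty$, depend only on $n\bmod q$.

Thus $\mathcal N_{J,u}(B)$ consists exactly of the points $t_u(n)$ counted in Lemma 2.4, for $r$ in a fixed set of classes. It follows that $|\mathcal N_{J,u}(B)|/(B\Lambda(L))$ tends to a limit $c_{J,u}\ge0$.

Any finite collection of the sets $\mathcal N_{J,u}(B)$ is pairwise disjoint for large $B$. For each $R$, a finite collection independent of $B$ covers all the $R$-regular points being counted. Step 1 now gives (1.2), with
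$$c=\sum_{J,u}c_{J,u}<\infty,$$
provided that $c>0$.

*Step 3: a lower bound outside any thin set.* Let $Z'\subset T(\mathbb Q)\subset\mathbb P^d(\mathbb Q)$ be thin, and write it as a finite union of thin sets of types I and II. For each piece there are infinitely many primes $p$ for which its reduction misses a positive proportion of $\mathbb P^d(\mathbb F_p)$ [Se08, §3.6].

Take $t_0\in\mathcal S$. We can choose distinct primes $p_j\nmid q_{t_0}$, one for each piece, and points $\xi_j\in T(\mathbb F_{p_j})$ such that no point of $Z'$ reduces to $\xi_j$ for every $j$.

Apply Proposition 2.2 to $(t_0,\mathcal A)$, with $q$ equal to $\prod p_j$ times a high power of $q_{t_0}$. Choose $r\equiv1$ modulo that power, and choose $r$ modulo $p_j$ so that $t_{t_0}(r)$ reduces to $\xi_j$. This is possible because the $v_\alpha$ generate $\mathbb Z^d$. Since $\kappa(r)>0$, we obtain $t_1\in\mathcal S\setminus Z$ reducing to every $\xi_j$.

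Now take any dominant $J$. Apply Lemma 2.4 to $(t_1,J)$, with $r=1$ and $q$ a high power of $q_{t_1}\prod p_j$. This produces $\gg B\Lambda(L)$ points of height at most $B$ in $\mathcal S\setminus(Z\cup Z')$, and completes the proof. ∎

### 2.2. Proof of Lemma 2.3

The non-zero faces of the cone $\{x\ge0:\pi(x)=0\}$ correspond, through their supports, to the balanced sets. The face $C_J$ with support $J$ satisfies
$$\gamma(J)=\dim C_J-\sum_{\alpha\in J}(1-\delta_\alpha).\tag{2.4}$$
Choose $x^J$ in its relative interior with $\ell(x^J)=1$.

Barycentric subdivision splits $P_J(L)$ into simplices, one for each chain of balanced sets $J_1\subset\dots\subset J_r=J$ with $\dim C_{J_i}=i$. The simplex consists of the points
$$x=\sum_{i=1}^r(s_i-s_{i+1})x^{J_i},\qquad L=s_1\ge\dots\ge s_r\ge s_{r+1}=0,$$
and its measure is a constant times $ds_2\cdots ds_r$. Put $J_0=\emptyset$. For $\alpha\in J_i\setminus J_{i-1}$, the ratio $x_\alpha/s_i$ is a convex combination of fixed positive numbers. It is a continuous function of the ratios $s_{l+1}/s_l\in[0,1]$.

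Split the simplex according to the last index $j$ with $s_j\ge1$. The variables $s_i$ with $i>j$ lie in $[0,1]$ and contribute a bounded factor. Put $\lambda_i=\log(s_i/s_{i+1})$ for $i<j$ and $\lambda_j=\log s_j$. These numbers are non-negative and sum to $\log L$. By (2.4),
$$W(x)\,ds_2\cdots ds_j\asymp L^a\exp\Big(-\sum_{i\le j}\big(a+1-\gamma(J_i)\big)\lambda_i\Big)\,d\lambda_1\cdots d\lambda_{j-1}.\tag{2.5}$$
Suppose $k$ of the sets $J_1,\dots,J_j$ are critical. The integral of (2.5) is $O(L^a(\log L)^{k-1})$ if $k\ge1$, and $o(L^a)$ if $k=0$. As $k\le b+1$, this proves (1).

For (2) we may assume $k=b+1$. The last critical set $J_i$ with $i\le j$ is then dominant. The region where $\lambda_l>r^{-1}\log R$ for some non-critical $J_l$ contributes $O(R^{-\eta}\Lambda(L))$, for some $\eta>0$. Outside it we have $x_\alpha\le s_{i+1}\le R$ for $\alpha\notin J_i$.

In what remains, the region $\lambda_i\le2\log\log L$ contributes $o(\Lambda(L))$ if $b\ge1$, and is eventually empty if $b=0$. Everywhere else $s_i\ge(\log L)^2$, so $x\in G(R,L)$ for large $L$. This proves (2).

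In (3) we have $j=r$ and $J_r$ is critical. With $\prod x_\alpha^{\delta_\alpha-1}$ in place of $W$, relation (2.5) becomes an equality once we insert a positive continuous function of $(e^{-\lambda_i})_{i<r}\in[0,1]^{r-1}$. Since $\min x_\alpha\asymp s_r$, the domain lies between two simplices of the form
$$\lambda_i\ge0,\qquad\sum_{i<r}\lambda_i\le(1+o(1))\log L.$$
Let $k'$ be the number of critical sets among $J_1,\dots,J_{r-1}$, and rescale the corresponding $\lambda_i$ by $\log L$. By dominated convergence, the integral is asymptotic to a positive constant times $L^a(\log L)^{k'}$. We always have $k'\le b$, with equality for some chain because $J$ is dominant. ∎

## 3. Counting in boxes

Throughout this section $(u,J)$ is generic, $q_u\mid q$, and
$$\mathcal M=\prod_{\alpha\in J}M_\alpha(\log eM_\alpha)^{\delta_\alpha-1}.$$

### 3.1. Proofs of Propositions 2.1 and 2.2

Let $V\subset\mathbb F_2^d$ be the span of the $v_\alpha$ with $\alpha\in J$. For $\alpha\in J$, $m\in V^*=\operatorname{Hom}(V,\mathbb F_2)$ and $p\nmid q$, define
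$$g_{\alpha,m}(p)=\frac1{|V|}\sum_{w\in V}(-1)^{m(w)}\,1_{E_\alpha}\big(p,\sigma_p(u)+w\big).$$
Extend $g_{\alpha,m}$ to a multiplicative function supported on the squarefree integers coprime to $q$. Then $|g_{\alpha,m}|\le g_{\alpha,0}\le1$. By quadratic reciprocity, $g_{\alpha,m}(p)$ depends only on $p\bmod q_u$. By the invariance of $E_\alpha$, it vanishes unless $m(v_\alpha)=0$.

To find the mean of $g_{\alpha,0}$, expand $1_{E_\alpha}$ in the characters $\chi(p)(-1)^{\langle\xi,\sigma\rangle}$, with $\chi$ modulo $q_0$ and $\xi\in\mathbb F_2^d$. Averaging over $V$ leaves the Dirichlet characters $\chi(p)\big(\frac{u^\xi}p\big)$ with $\xi\perp V$. If $\xi\ne0$, genericity shows that the conductor has a prime factor not dividing $q_0$. Hence, for $p\nmid q$, the difference $g_{\alpha,0}(p)-\delta_\alpha$ is a combination of $O(1)$ non-principal characters modulo $q$, with bounded coefficients.

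Estimate the primes up to $\exp(q^{\varepsilon})$ trivially and the rest by the Siegel–Walfisz theorem. This gives
$$\sum_{p\le x}\frac{g_{\alpha,0}(p)}p\le\delta_\alpha\log\log ex+\varepsilon\log q+O(1).$$
A multiplicative function $f$ supported on squarefree integers, with $0\le f(p)\le2$, satisfies [Te15, Chapter III.3]
$$\sum_{k\le x}f(k)\ll\frac x{\log ex}\exp\sum_{p\le x}\frac{f(p)}p.$$
Writing $\tau_y(k)=2^{\#\{p\le y:\ p\mid k\}}$, we conclude that
$$\sum_{k\le x}g_{\alpha,0}(k)\tau_y(k)\ll q^\varepsilon x(\log ex)^{\delta_\alpha-1}\log ey\qquad(x,y\ge1).\tag{3.1}$$

Now let $\prod n_\alpha$ be squarefree and coprime to $q$. For $p\mid n_\alpha$, Fourier inversion on $V$ gives
$$1_{\Omega_p}(t_u(n))=\sum_{m(v_\alpha)=0}g_{\alpha,m}(p)\prod_{\beta\ne\alpha}\Big(\frac{n_\beta}p\Big)^{m(v_\beta)}.$$
Let $I$ be the set of pairs $i=(\alpha_i,m_i)\in J\times V^*$ with $m_i(v_{\alpha_i})=0$. Multiplying over $p$, we find that the indicator function of the good tuples is $\sum_kF(k)$. Here $k\in\mathbb N^I$ runs over the factorizations $n_\alpha=\prod_{\alpha_i=\alpha}k_i$, and
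$$F(k)=\mu^2\Big(\prod_ik_i\Big)\prod_ig_i(k_i)\prod_{i,j}\Big(\frac{k_j}{k_i}\Big)^{m_i(v_{\alpha_j})}.$$
A symbol with exponent $0$ is read as $1$.

Call $i$ and $j$ *linked* if $m_i(v_{\alpha_j})\neq m_j(v_{\alpha_i})$. This forces $\alpha_i\ne\alpha_j$. Given $k$, call $i$ *active* if $k_i>1$. An active index is *oscillating* if it is linked to an active index, and *quiet* otherwise. Let $K(k)$ be the largest $k_i$ with $i$ oscillating, and put $K(k)=1$ if there is no such index.

**Lemma 3.1.** *Suppose every $n_\alpha>1$. Then there is at most one quiet index above each $\alpha$. If there is one above every $\alpha$, then $K(k)=1$.*

*Proof.* Choose an active index $(\beta,m_\beta)$ for each $\beta\in J$. If $(\alpha,m)$ is linked to none of them, then $m(v_\beta)=m_\beta(v_\alpha)$ for all $\beta$. This determines $m$, which proves the first claim.

For the second, choose the indices $(\beta,m_\beta)$ to be quiet. No active index is linked to any of them. So there is just one active index above each $\alpha$, and it is quiet. ∎

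The next two lemmas are proved in Subsection 3.2.

**Lemma 3.2.** *Let $\psi_\alpha$ be Dirichlet characters modulo $q$, let $1<\theta\le e$, and let $M_\alpha,Y\ge1$. Then*
$$\sum_{\substack{k:\ M_\alpha<n_\alpha\le\theta M_\alpha\\ Y<K(k)\le2Y}}F(k)\prod_\alpha\psi_\alpha(n_\alpha)\ll\frac{q^\varepsilon\mathcal M}{(\log eY)^2}.$$

**Lemma 3.3.** *Fix $u$, $q$ and $\theta$, and let $f_\alpha=g_{\alpha,m_\alpha}\psi_\alpha$. As $\min M_\alpha\to\infty$,*
$$\sum_{M_\alpha<n_\alpha\le\theta M_\alpha}\mu^2\Big(\prod n_\alpha\Big)\prod f_\alpha(n_\alpha)=(c_f+o(1))(\theta-1)^{|J|}\mathcal M.$$
*If $f_\alpha=g_{\alpha,0}$ for all $\alpha$, then $c_f$ is a positive number $c_0$ independent of $\theta$. Otherwise $c_f=0$.*

*Proof of Propositions 2.1 and 2.2 assuming Lemmas 3.2 and 3.3.* A term with $K(k)=1$ has exactly one active index above each $\alpha$. By (3.1), these terms contribute $O(q^\varepsilon\mathcal M)$. Summing Lemma 3.2 over $Y=1,2,4,\dots$ gives the same bound for the others. This proves Proposition 2.1.

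For Proposition 2.2, we detect the congruences by characters. If $K(k)>1$, then by Lemma 3.1 some $n_\alpha$ is a product of oscillating variables. Hence $K(k)\ge(\min M_\alpha)^{1/|I|}$, and Lemma 3.2 shows that these terms contribute $o(\mathcal M)$.

The remaining terms are indexed by the tuples $\mathbf m=(m_\alpha)$ for which the indices $(\alpha,m_\alpha)\in I$ are pairwise unlinked. By quadratic reciprocity, the symbols in $F$ multiply to
$$\epsilon_{\mathbf m}(r)=\prod_{\{\alpha,\beta\},\ \alpha\ne\beta}(-1)^{m_\alpha(v_\beta)(r_\alpha-1)(r_\beta-1)/4}.$$
Lemma 3.3 therefore gives the asserted formula, with
$$\kappa(r)=\frac{c_0}{|(\mathbb Z/q)^\times|^{|J|}}\sum_{\mathbf m}\epsilon_{\mathbf m}(r)\prod_{\alpha\in J}\ \sum_{\psi:\ g_{\alpha,m_\alpha}\psi=g_{\alpha,0}}\overline{\psi(r_\alpha)}.$$
This number is non-negative, being a limit of normalized counts.

On primes $p\nmid q$, the functions $g_{\alpha,m}$ have period $q_u$, and $g_{\alpha,0}$ is not identically zero. So every $\psi$ in the inner sum factors through $(\mathbb Z/q_u)^\times$. If $r\equiv1\pmod{q_u}$, all the summands equal $1$. The summand with $\mathbf m=0$ and principal characters is present, so $\kappa(r)>0$. ∎

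### 3.2. Proofs of Lemmas 3.2 and 3.3

We use two character sum estimates. The first is [FK07, Lemma 15]: if $|a_k|,|b_l|\le1$ and both sequences are supported on odd squarefree integers, then
$$\sum_{k\le x}\sum_{l\le y}a_kb_l\Big(\frac kl\Big)\ll xy\,(x^{-1/4}+y^{-1/4})\qquad(x,y\ge1).\tag{3.2}$$
The second is a standard consequence of the Siegel–Walfisz theorem.

**Lemma 3.4.** *Let $g$ be multiplicative and supported on squarefree integers coprime to $q$. Suppose that $|g|\le1$ and that $g(p)$ depends only on $p\bmod q$. Let $h>1$ be squarefree and coprime to $q$. Then, for $s\in\mathbb N$ and any interval $\mathcal I\subset[1,x]$,*
$$\sum_{k\in\mathcal I,\ (k,s)=1}g(k)\Big(\frac kh\Big)\ll(qh)^\varepsilon\tau_x(s)\,x(\log ex)^{-A}.$$

*Proof.* We may assume that $x$ is large and $qh\le(\log x)^{A/\varepsilon}$. Put $z=\exp\sqrt{\log x}$. There are $O(x\exp(-\frac12\sqrt{\log x}))$ integers $k\le x$ with no prime factor above $z$.

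Write every other $k$ as $k'p$, where $p$ is its largest prime factor, and fix $k'\le x/z$. Then $p$ runs over an interval in $(z,x/k']$. The function $g(p)(\frac ph)$ has mean zero on $(\mathbb Z/qh)^\times$. By the Siegel–Walfisz theorem, its sum over this interval is $O((x/k')(\log x)^{-A-1})$. Omitting the primes dividing $s$ changes the sum by at most $\tau_x(s)$. Summing over $k'$ proves the lemma. ∎

*Proof of Lemma 3.2.* Put $\mathcal L=\log eY$. There are $O(1)$ choices for the set of active indices, and we fix one. This determines the set $I^*$ of oscillating indices.

Order $I$, and fix the first $i\in I^*$ with $k_i>Y$. Fix also the first $j$ linked to $i$ with $k_j>\mathcal L^{4A}$, or the fact that there is none. Together with $K(k)\le2Y$, these choices confine each variable to an interval.

Next restrict each $k_l$ to a range $[N_l,2N_l)$, with $N_l$ a power of $2$. There are $O(\mathcal L)$ choices for each oscillating index. We must have
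$$\prod_{\alpha_l=\alpha}N_l\asymp M_\alpha,\tag{3.3}$$
so by Lemma 3.1 there remain only $O(1)$ choices for the quiet indices. Thus there are $O(\mathcal L^{|I|})$ boxes in all.

Fix a box and the values of the quiet variables, and let $s_0$ be their product. Take their weights $g_l(k_l)$ outside the sum. We claim that the remaining sum over the oscillating variables is
$$\ll q^\varepsilon\tau_{2Y}(s_0)\,\mathcal L^{-A}\prod_{l\in I^*}N_l.\tag{3.4}$$

Suppose first that $j$ exists, and fix all variables except $k_i$ and $k_j$. Since $\alpha_i\ne\alpha_j$, the conditions $M_\alpha<n_\alpha\le\theta M_\alpha$ constrain these two variables separately. Exactly one of $(\frac{k_i}{k_j})$ and $(\frac{k_j}{k_i})$ occurs in $F$, and it enforces their coprimality. So (3.2) applies. As $N_i\gg Y$ and $N_j\gg\mathcal L^{4A}$, it gives (3.4).

If $j$ does not exist, fix all variables except $k_i$. Let $s$ be their product, and let $h$ be the product of those whose indices are linked to $i$. Then $1<h\le\mathcal L^{4A|I|}$, and we may assume that $s$ is squarefree and coprime to $q$. By reciprocity, the summand is a constant of modulus at most $1$ times
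$$g_i(k_i)\psi_{\alpha_i}(k_i)\chi(k_i)\Big(\frac{k_i}h\Big)1_{(k_i,s)=1},$$
where $\chi$ is a character modulo $4$. Apply Lemma 3.4 with $x=2Y$ and a sufficiently large exponent. Summing the factor $\tau_{2Y}(s)$ over the other oscillating variables costs at most $O(\mathcal L^{|I|})$. This again gives (3.4).

It remains to sum over the quiet variables. If $l$ is quiet and $\alpha=\alpha_l$, then (3.3) gives $\log eM_\alpha\ll\mathcal L\log eN_l$. Hence, by (3.1),
$$\sum_{k_l<2N_l}|g_l(k_l)|\,\tau_{2Y}(k_l)\ll q^\varepsilon N_l(\log eM_\alpha)^{\delta_\alpha-1}\mathcal L^2 .$$
If there is no quiet index above $\alpha$, then $\log eM_\alpha\ll\mathcal L$, so $1\ll(\log eM_\alpha)^{\delta_\alpha-1}\mathcal L$. Altogether the sum in the lemma is
$$\ll q^{(|J|+1)\varepsilon}\mathcal L^{|I|+2|J|-A}\mathcal M.$$
Taking $A$ large and rescaling $\varepsilon$ finishes the proof. ∎

*Proof of Lemma 3.3.* Let $z_\alpha$ be the mean of $f_\alpha(p)$ over the reduced classes modulo $q$. Since $|f_\alpha|\le g_{\alpha,0}$, we have $\operatorname{Re}z_\alpha\le\delta_\alpha$, with equality only if $f_\alpha=g_{\alpha,0}$.

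The prime number theorem in progressions gives $\sum_{p\le x}f_\alpha(p)\log p=z_\alpha x+O_q(x(\log x)^{-A})$ for every $A$. Under this hypothesis, the Landau–Selberg–Delange theorem [GK19, Theorem 1] states that
$$\sum_{k\le x}f_\alpha(k)=\Big(\frac1{\Gamma(z_\alpha)}\prod_p\Big(1+\frac{f_\alpha(p)}p\Big)\Big(1-\frac1p\Big)^{z_\alpha}+o(1)\Big)x(\log x)^{z_\alpha-1}.\tag{3.5}$$

To separate the variables, write
$$\mu^2\Big(\prod n_\alpha\Big)\prod f_\alpha(n_\alpha)=\sum_{n_\alpha=l_\alpha k_\alpha}\omega(l)\prod f_\alpha(k_\alpha).$$
Here $\omega$ is the multiplicative function on $\mathbb N^J$ whose generating series at $p$ is
$$\Big(1+\sum_\alpha f_\alpha(p)X_\alpha\Big)\prod_\alpha\big(1+f_\alpha(p)X_\alpha\big)^{-1}.$$
This series has bounded coefficients and no linear terms. Therefore $\sum_l|\omega(l)|\prod l_\alpha^{-3/4}<\infty$.

By (3.1), the sum over $k$ for a given $l$ is $O_q(\mathcal M\prod l_\alpha^{-1}\log el_\alpha)$. We may thus apply (3.5) for each $l$ and use dominated convergence. The limit is zero if some $\operatorname{Re}z_\alpha<\delta_\alpha$. Otherwise we obtain
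$$c_0=\prod_{\alpha\in J}\Gamma(\delta_\alpha)^{-1}\prod_p\Big(1+\frac1p\sum_{\alpha\in J}g_{\alpha,0}(p)\Big)\Big(1-\frac1p\Big)^{\sum_{\alpha\in J}\delta_\alpha}.$$
The factors are positive and their logarithms form a convergent series, so $c_0>0$. ∎

## 4. Applications of Theorem B

*Proof of Theorem A.* The algebraic part of $\operatorname{Br}T$ is $\operatorname{Br}\mathbb Q\oplus H^1(\mathbb Q,\mathbb Q/\mathbb Z)^d$. The quotient by it embeds in the Galois invariants of $\Lambda^2\mathbb Z^d\otimes\mathbb Q/\mathbb Z(-1)$, which form $\Lambda^2\mathbb Z^d\otimes\mathbb Z/2$; see [CS21, Chapter 9]. Hence every class is a sum of a constant class, cyclic algebras $(\chi,t_i)$ with $\chi$ a Dirichlet character, and quaternion algebras $(t_i,t_j)$.

Write the elements of $\mathscr B$ in this form. Let $q_0$ be divisible by $8$, by the conductors of the characters, by the primes at which the constant classes ramify, and by the primes with $h_p\ne1$. Let $\Omega_\nu$ be the set of points of $T(\mathbb Q_\nu)$ at which $\mathscr B$ vanishes. These sets define $\mathcal S$, by the Albert–Brauer–Hasse–Noether theorem. They are invariant under multiplication by $k$-th powers for a suitable $k$, and they contain $T(\mathbb Z_p)$ for $p\nmid q_0$.

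Let $p\nmid q_0$ and $\operatorname{ord}_pt=v_\alpha=(w_1,\dots,w_d)$, and put $\sigma=\sigma_p(t)$. Viewed as roots of unity, the local invariants of $(\chi,t_i)$ and $(t_i,t_j)$ are
$$\chi(p)^{w_i}\qquad\text{and}\qquad\Big(\frac{-1}p\Big)^{w_iw_j}(-1)^{w_j\sigma_i+w_i\sigma_j}.$$
Their residues along $D_\alpha$ are $\chi^{w_i}$ and the square class of $(-1)^{w_iw_j}t_i^{w_j}t_j^{-w_i}$.

Thus the invariant of $\mathfrak b\in\mathscr B$ is a character $\chi_{\mathfrak b}(p)(-1)^{\langle m_{\mathfrak b},\sigma\rangle}$ of $(\mathbb Z/q_0)^\times\times\mathbb F_2^d$, with $m_{\mathfrak b}\in v_\alpha^\perp$. Its residue is the sum of $\chi_{\mathfrak b}$ and the square class of $t^{m_{\mathfrak b}}$. The lattice $v_\alpha^\perp$ is saturated in $\mathbb Z^d$, and it is the character lattice of the open torus of $D_\alpha$. So the residue vanishes exactly when this character is trivial.

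Let $E_\alpha$ be the common kernel of these characters. It contains $(1,v_\alpha)$ and has index $|\partial_\alpha\mathscr B|$. Hence $(\Omega_\nu)$ is admissible with $\delta_\alpha=1/|\partial_\alpha\mathscr B|$, and Theorem B applies. ∎

*Proof of Corollary 1.2.* We have $a=\gamma(\mathcal A)-1$ and $b=0$ exactly when $\mathcal A$ is the only critical set. If $J\ne\mathcal A$ is balanced, then $C_J$ is a proper face of $C_{\mathcal A}$, so (2.4) gives $\gamma(\mathcal A)-\gamma(J)\ge1-\Delta$. If $\rho=1$, there is no such $J$. ∎

*Proof of Corollary 1.5.* Let $q_0$ be divisible by $8c_1\cdots c_k$ and by the primes with $h_p\ne1$. Let $\Omega_\nu$ be the set of $t$ for which the quadric has a $\mathbb Q_\nu$-point. These sets are invariant under multiplication by squares, and they define $\mathcal S$ by the Hasse–Minkowski theorem. Since $k\ge3$, they contain $T(\mathbb Z_p)$ for $p\nmid q_0$.

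Suppose that $p\nmid q_0$ and $\operatorname{ord}_pt=v_\alpha$. Divide the variables into two groups according to the parity of $\langle m_j,v_\alpha\rangle$. By Springer's theorem, $t\in\Omega_p$ exactly when one of the two resulting forms over $\mathbb F_p$ is isotropic. This depends only on $p\bmod q_0$ and $\sigma_p(t)$, and so defines a set $E_\alpha$.

Adding $v_\alpha$ to $\sigma_p(t)$ rescales one form and leaves the other unchanged up to squares. Hence $E_\alpha$ has the required invariance. Finally, one of the forms has rank at least $2$, so $(1,0)\in E_\alpha$. The family is therefore admissible. ∎
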